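\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\diam}{\operatorname{diam}}

\title[Strictly ergodic smooth models on the two-torus]{Characterisation of the
ergodic systems which have a strictly ergodic smooth model on the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the Jewett-Krieger Theorem, every ergodic system has a strictly ergodic
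topological model. We determine the systems for which this model can be a smooth
diffeomorphism of the two-torus. A non-atomic ergodic system is isomorphic to a
strictly ergodic $\cC^\infty$-diffeomorphism of $\T^2$ if and only if it is
generated by finite partitions whose mean block entropies are summable along the
tower sequence $1,2,4,16,65536,\ldots$

The same condition characterises the ergodic measures of $\cC^2$-diffeomorphisms
of $\T^2$ without periodic points. It holds for all systems with discrete
spectrum and all subshifts of polynomial or stretched exponential complexity,
but fails for the generic two-to-one extension of any irrational rotation.
\medskip

\noindent{\em 2020 Mathematics Subject Classification.} 37C40 (primary), 37A35,
37B05, 37E30 (secondary).
\end{abstract}

\maketitle

\section{Introduction}

The Jewett-Krieger Theorem states that every ergodic system is isomorphic to a
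strictly ergodic, that is, minimal and uniquely ergodic, homeomorphism of a
compact metric space \cite{Jewett,Krieger}. Much of this freedom survives on the
two-torus. B\'eguin, Crovisier and Le Roux showed that every ergodic extension
of an irrational rotation is isomorphic to a strictly ergodic homeomorphism of
$\T^2$ \cite{BCL}. For diffeomorphisms there is an obstruction, since by a
theorem of Katok a minimal $\cC^2$-diffeomorphism of a surface has zero entropy
\cite{Katok}. This leaves the question which systems of zero entropy occur.

Positive results come mainly from the Anosov-Katok method \cite{AK,FK}. It yields
non-standard smooth realisations of Liouvillean rotations \cite{FSW} and of the
circular systems of Foreman and Weiss \cite{FW}. Haupt and J\"ager used it to
construct strictly ergodic torus diffeomorphisms which are isomorphic or
finite-to-one extensions of Liouvillean rotations, the latter with a singular
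continuous spectral component \cite{HJ}. Their article is the starting point of
the present one. They point out that smoothness comes with a loss of generality,
as the topological construction of Downarowicz and Glasner \cite{DG} works over
a prescribed base, and they compare their examples with Thue-Morse subshifts.
Recently, Wang, Yu and Zhou extended the method to obtain mixing
pseudo-rotations \cite{WYZ}. In the negative direction, there is a system of zero
entropy without a volume-preserving smooth model in any dimension \cite{OpenAI}.

Our aim is to answer the above question completely. By a {\em system} we mean an
invertible measure-preserving transformation $T$ of a non-atomic standard
probability space $(X,\mu)$. Let
\[
n_0=1,\qquad n_{k+1}=2^{n_k},\qquad \log^*n=\max\{k\mid n_k\le n\}.
\]
Given a finite measurable partition $P$, write $P^n=\bigvee_{t=0}^{n-1}T^{-t}P$
and denote Shannon entropy by $H$. We call $P$ {\em summable} if
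\begin{equation}\label{e.summable}
\sum_{k=0}^\infty \frac{H(P^{n_k})}{n_k}\ <\ \infty ,
\end{equation}
and we call the system {\em summable} if its summable partitions generate the
$\sigma$-algebra.

\begin{thm}\label{t.main}
For an ergodic system $(X,\mu,T)$, the following are equivalent.
\begin{enumerate}[(a)]
\item The system is summable.
\item It is isomorphic to a strictly ergodic $\cC^\infty$-diffeomorphism of
$\T^2$ with its unique invariant measure.
\item It is isomorphic to $(\T^2,\nu,\varphi)$, where $\varphi$ is a
$\cC^2$-diffeomorphism without periodic points and $\nu$ is an invariant measure.
\end{enumerate}
\end{thm}

Zero entropy means that the terms in (\ref{e.summable}) tend to zero. As the
$n_k$ grow extremely fast, summability asks for very little more.

\begin{cor}\label{c.examples}
The following ergodic systems are isomorphic to strictly ergodic
$\cC^\infty$-diffeomorphisms of $\T^2$.
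\begin{enumerate}[(a)]
\item All systems with discrete spectrum, including odometers, Diophantine circle
rotations and rotations of infinite-dimensional tori.
\item All systems with a finite generator such that
$H(P^n)=O(n/(\log^*n)^{1+\eps})$ for some $\eps>0$. These include interval
exchanges and the Thue-Morse, Rudin-Shapiro and Chacon subshifts.
\item All non-atomic ergodic measures of $\cC^1$-diffeomorphisms $f$ of compact
manifolds with $\log\|Df^n\|=O(n^\gamma)$ for some $\gamma<1$, such as nilsystems
and horocycle maps of compact hyperbolic surfaces.
\item All ergodic joinings of countably many summable systems.
\end{enumerate}
\end{cor}

Nevertheless, zero entropy does not suffice. The dividing line runs through the
class of finite-to-one extensions of rotations studied in \cite{HJ}.

\begin{thm}\label{t.generic}
Let $\omega$ be irrational. For a residual set of measurable functions
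$u:\T^1\to\Z/2\Z$, in the topology of convergence in measure, the skew product
$(x,j)\mapsto(x+\omega,j+u(x))$ is ergodic but not summable.
\end{thm}

By \cite{BCL}, these systems do have strictly ergodic continuous models on $\T^2$.
We stress that Theorem~\ref{t.main} concerns the isomorphism class only. We do
not claim that the invariant measure is smooth, and unlike \cite{HJ} we do not
prescribe the maximal equicontinuous factor.

The implication (c)$\Rightarrow$(a) rests on a finite-time closing lemma. For
area-preserving maps, such lemmas and the resulting towers of exponentials are
due to Avila, Fayad, Le Calvez, Xu and Zhang \cite{AFLXZ} and to Fayad and Zhang
\cite{FZ}. The main work lies in (a)$\Rightarrow$(b), where we borrow several
ideas. Small perturbations are amplified by the dynamics, as in the
renormalisation results of Turaev \cite{Turaev} and of Berger, Gourmelon and
Helfter \cite{BGH}. Conjugacies are spread along towers of a fixed rotation, as in
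\cite{BCL,WYZ}. A baker's map serves as a tape \cite{Moore}, and it is run
backwards to remove its traces \cite{Bennett}. What makes the two implications
meet is that the amplification is passed from one scale to the next almost
without loss, and that the time needed to select an orbit segment is proportional
to its information content.\medskip

\noindent{\em Structure of the article:} Section~\ref{Prelim} collects the
preliminaries, and Section~\ref{Necessity} shows that summability is necessary.
The diffeomorphism is constructed in Section~\ref{Construction}. In
Section~\ref{Isomorphism} we prove that it is a strictly ergodic model of the
given system. Section~\ref{Examples} contains the proofs of
Corollary~\ref{c.examples} and Theorem~\ref{t.generic}.

\section{Preliminaries}\label{Prelim}

The letter $C$ denotes constants which may change from line to line.

\subsection{Summable partitions and markers}

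The sequence $H(P^n)/n$ is non-increasing, and joins, coarsenings and
$T$-translates of summable partitions are summable. Hence a summable system has
summable partitions $P_1\le P_2\le\ldots$ which separate the points of a set of
full measure.

\begin{lem}\label{l.markers}
In a summable ergodic system, the $P_i$ can be chosen such that there are sets $M$
of arbitrarily small positive measure with the following property. For every $n$,
given the $P_1$-name of $x$ of length $n$, there are at most $(n+1)^6$
possibilities for the set $\{0\le t<n\mid T^tx\in M\}$.
\end{lem}

\begin{proof}
If every $P_i$ generates a finite factor, let $M$ be an atom of one of these
factors. Its visiting times form an arithmetic progression. Otherwise, we may
assume that $P_1$ generates a non-atomic factor, and let $M$ be an atom of $P_1^L$
with $L$ large. The visits at times $t\le n-L$ can be read off the name. The
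remaining times lie in two intervals of diameter at most $L/2$. By the theorem of
Fine and Wilf \cite{FineWilf}, every period $\le L/2$ of a word of length $L$ is a
multiple of its least period. So the visits in each of the two intervals form an
arithmetic progression.
\end{proof}

\subsection{A torus rotation and its towers}\label{Towers}

Let $R$ be the rotation of $\T^2$ by $(\alpha,\beta)$, where
\[
\alpha=\tanh 1=[0;1,3,5,\ldots],\qquad \beta=\tanh\tfrac12=[0;2,6,10,\ldots].
\]
A non-trivial integer combination of $1,\alpha,\beta$ equals
$p(e)/((e^2+1)(e+1))$, where $p\ne0$ is an integer polynomial of degree at most
three. By \cite{Mahler}, $|p(e)|$ is bounded below by a constant times a negative
power of the height of $p$. So $(\alpha,\beta)$ is Diophantine, and by the
Erd\H{o}s-Tur\'an-Koksma inequality \cite{KN} the discrepancy of $R$-orbits decays
polynomially.

Let $\omega_k=\beta$ for even $k$ and $\omega_k=\alpha$ for odd $k$. Let $q_0$ be a
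large continued fraction denominator of $\omega_0$, and $q_{k+1}$ the least
denominator of $\omega_{k+1}$ with $\log_2q_{k+1}\ge q_k^{1/10}$. Then
$\log_2q_{k+1}\le2q_k^{1/10}$ and $q_k\ge n_k$. We put $\eps_k=1/\log q_k$. By $o(1)$
we denote quantities which tend to zero as $q_0\to\infty$, uniformly in $k$. For
instance, $q_{k-1}^C=q_k^{o(1)}$. There are integers $N_k\le q_k^C$ such that
\begin{equation}\label{e.equi}
\big|\#\{0\le t<N\mid R^tz\in Q\}-N\operatorname{area}(Q)\big|\ \le\ Nq_k^{-10}
\end{equation}
for all $N\ge N_k$, all $z\in\T^2$ and all rectangles $Q$.

We refer to $k$ as the {\em level}. All objects of level $k$ are described for even
$k$. For odd $k$, the two coordinates are exchanged.

By the standard two-tower decomposition of a circle rotation, there is an open
interval $I_k$ whose translates $I_k+t\omega_k$, $0\le t<q_k$, are disjoint. Since
the partial quotients grow linearly, these translates cover measure at least
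$1-\eps_k$ and miss an interval of length $q_k^{-2}$. Let $I_k^\circ$ be the closed
concentric interval of length $(1-2\eps_k)|I_k|$, and
\[
B_k=\T^1\times I_k,\qquad B_k^\circ=[\eps_k,1-\eps_k]\times I_k^\circ,\qquad
\cT_k=\bigcup_{0\le t<q_k}R^tB_k .
\]
The annuli $R^tB_k$ are the {\em floors} of the tower $\cT_k$. Floors of consecutive
levels are perpendicular.

We are still free to translate $I_k$. We will choose points $z_k$, and let $O_k$ be
the closed square with centre $z_k$ and side $2q_k^{-3}$. We place $I_k$ such that
the concentric square of twice this size misses $\cT_k$. We will always have
$z_{k+1}\in O_k$. Hence $O_k$ is disjoint from $\cT_0,\ldots,\cT_k$.

\subsection{Perturbations along a tower}

Let $\chi$ be a diffeomorphism with compact support in $\cT_k$, and let $\chi_t$ be
the restriction of $R^{-t}\chi R^t$ to $B_k$. The {\em passage map} of $\chi$ is
$G=\chi_{q_k-1}\cdots\chi_0$, extended by the identity outside $B_k$.

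\begin{lem}\label{l.passage}
We have $R\chi=h(RG)h^{-1}$ for a diffeomorphism $h$ which is the identity on $B_k$
and outside $\cT_k$.
\end{lem}

\begin{proof}
On $R^tB_k$ with $0<t<q_k$, let $h=R^t\chi_{t-1}\cdots\chi_0G^{-1}R^{-t}$. For $t=q_k$
this formula gives the identity. The relation $hRG=R\chi h$ follows floor by floor,
since $R$ maps neither the top floor nor the complement of $\cT_k$ into a floor
with $0<t<q_k$.
\end{proof}

\subsection{A diffeomorphism of the line}

By a {\em translate} of a map $\sigma:\R\to\R$ we mean $y\mapsto p+\sigma(y-p)$, and
we call $p$ its centre. We write $[f,g]=fgf^{-1}g^{-1}$. The relations behind the
next lemma are those of Thompson's group $F$ \cite{CFP}.

\begin{lem}\label{l.sigma}
There is a $\cC^\infty$-diffeomorphism $\sigma$ of $\R$, supported in $[-1,1]$, with
the following properties.
\begin{enumerate}[(a)]
\item On any interval $U\ni0$ of length $N\ge1$, the map $y\mapsto y/2$ agrees with a
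product of at most $CN^2$ translates of $\sigma^{\pm1}$ with centres within
distance $1$ of $U$.
\item $\sigma=[\sigma_1,\sigma_2]$, where $\sigma_1,\sigma_2$ are products of
translates of $\sigma^{\pm1}$ with centres and supports in $[-1,1]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f_0$ be smooth and convex, with $f_0(y)=y$ for $y\le-1$ and $f_0(y)=2y$ for
$y\ge1$. For $p\in\Z$, let $f_p$ be its translate with centre $p$, and
$v_p=f_{p+1}f_p^{-1}$. Then $v_p(y)\le y$, with equality for $y\le p-1$, and
$v_p(y)=y-1$ for $y\ge p+4$. Put $\sigma=v_1^{-1}v_0$, which is supported in $[-1,5]$.
For $p<N$, the map $v_{p,N}=v_N^{-1}v_p$ is the product of the translates of $\sigma$
with centres $p,\ldots,N-1$, and it equals $v_p$ on $(-\infty,N-1]$. Therefore
\[
v_{N-1,N}\cdots v_{0,N}(y)\ =\ f_Nf_0^{-1}(y)\ =\ y/2\qquad(2\le y\le N-1).
\]
Further, $v_{-2,N}^{-1}(y)=y+1$ on $[1,N-2]$. So we obtain the homothety of $[2,N-1]$
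with ratio $1/2$ about any even integer in this interval.

For $p'\ge p+4$ we have $v_p^{-1}v_{p'}v_p=v_{p'+1}$. With $a=v_{0,5}$ and $b=v_{-5,5}$,
this gives $b^{-1}ab=v_1v_6^{-1}=v_{1,5}$. Hence
$\sigma=v_{1,5}^{-1}v_{0,5}=[b^{-1},a^{-1}]$. Rescaling the line by $1/16$ yields both
assertions.
\end{proof}

\section{Necessity of summability}\label{Necessity}

The implication (b)$\Rightarrow$(c) in Theorem~\ref{t.main} is trivial. In this
section we prove (c)$\Rightarrow$(a). Let $\varphi$ and $\nu$ be as in (c). Constants
may depend on them.

For a matrix $A$ with singular values $e^a\ge e^b$, let
\[
\psi(A)=|a|+|b|,\qquad D(A)=|a+b|,\qquad m(A)=\tfrac12(\psi(A)-D(A)).
\]
Thus $m(A)=\min(a,-b)$ if $a>0>b$, and $m(A)=0$ otherwise. Both $D$ and
$\psi=\max(|a+b|,a-b)$ are subadditive under products. Let
$\psi_n=\frac1n\int\psi(D\varphi^n)\,d\nu$ and define $D_n$ in the same way. These
non-negative numbers do not increase when $n$ is replaced by a multiple.

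In the next two lemmas, $n$ is large, $N=Ln$ is a multiple of $n$, and $g=\varphi^n$.
The first and second derivatives of $g^{\pm1}$ are bounded by $e^{Cn}$. Given
$x\in\T^2$, we write $x_i=g^i(x)$ and $A_i=Dg(x_{i-1})$, with singular values
$e^{a_i}\ge e^{b_i}$, and $A=A_L\cdots A_1$.

\begin{lem}\label{l.closing}
$\psi_n-D_n\le C(\psi_n-\psi_N)+C/n+e^{Cn}/N$.
\end{lem}

\begin{proof}
Let $m_i=m(A_i)$ and $\Delta=\sum_i\psi(A_i)-\psi(A)$. It suffices to show that
\begin{equation}\label{e.pointwise}
\textstyle\sum_im_i\ \le\ C\Delta+CL+e^{Cn}
\end{equation}
for every $x$. If $m(A)=0$, then $\psi(A)=D(A)\le\sum D(A_i)$, so that
$2\sum m_i\le\Delta$.

Suppose $m(A)>0$. Let $u_0,s_0$ be the most expanded and the most contracted unit
vector of $A$, and define unit vectors by $A_iu_{i-1}=e^{a_i'}u_i$ and
$A_is_{i-1}=e^{b_i'}s_i$. Put
\[
d_i=(|a_i|-a_i')+(|b_i|+b_i')+2 .
\]
Both brackets are non-negative, $\sum d_i=\Delta+2L$, and
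\begin{equation}\label{e.rates}
\min(a_i',-b_i')\ \ge\ 2+m_i-d_i .
\end{equation}
Let $\vartheta_i=-\log\sin\angle(u_i,s_i)$. Taking determinants gives
$\vartheta_i-\vartheta_{i-1}=(b_i'-b_i)-(a_i-a_i')$, so
$|\vartheta_i-\vartheta_{i-1}|\le d_i$. Note also that $m_i,d_i\le Cn$.

Call $i$ {\em good} if $\sum_{t\in J}m_t\ge100\sum_{t\in J}d_t$ for every interval
$J\subseteq\{1,\ldots,L\}$ containing $i$. The other indices are covered, with
multiplicity at most two, by intervals violating this inequality. They contribute
at most $200(\Delta+2L)$ to (\ref{e.pointwise}). It remains to show that there are at
most $e^{Cn}$ good indices. If $i$ is good, then $a_i'\ge2$ and $b_i'\le-2$, which
forces $\vartheta_{i-1}\le Cn$ and hence $\vartheta_i\le Cn$.

Let $i<j$ be good. For $i\le l\le j$, put
\[
M_l=\sum_{i<t\le l}m_t,\quad E_l=\sum_{i<t\le l}d_t,\quad
U_l=\min(M_l,M_j-M_l),\quad W_l=E_l-\frac{E_j}{M_j}M_l .
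\]
We have $E_l\le M_l/100+Cn$ and $E_j-E_l\le(M_j-M_l)/100$. Therefore
\begin{equation}\label{e.tempered}
E_j/M_j\le 1/100\qquad\text{and}\qquad |W_l|,\ \vartheta_l\ \le\ U_l/100+Cn .
\end{equation}
Let $p_l^\pm=\exp(-C_1n-U_l/2\mp W_l)$ with a large constant $C_1$. These numbers equal
$e^{-C_1n}$ for $l=i,j$. From (\ref{e.rates}) and $|U_l-U_{l-1}|\le m_l$ we get
\[
e^{a_l'}p_{l-1}^+\ge e^2p_l^+\qquad\text{and}\qquad e^{b_l'}p_{l-1}^-\le e^{-2}p_l^- .
\]
In the charts $(v^+,v^-)\mapsto x_l+v^+u_l+v^-s_l$, the map $g$ from chart $l-1$ to chart
$l$ has the form
\[
v\mapsto\big(e^{a_l'}v^++r_l^+(v),\ e^{b_l'}v^-+r_l^-(v)\big),\qquad
|r_l^\pm(v)|\le e^{Cn+\vartheta_l}|v|^2 .
\]
By (\ref{e.tempered}), $|r_l^\pm|\le\frac14\min(p_l^+,p_l^-)$ on the box
$|v^\pm|\le p_{l-1}^\pm$, if $C_1$ is large.

Suppose that $(x_i,u_i,s_i)$ and $(x_j,u_j,s_j)$ are $e^{-C_2n}$-close, where $C_2$ is
much larger than $C_1$. Then we may replace chart $j$ by chart $i$, and the last bound
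still holds with $\frac12$ in place of $\frac14$. Identify the indices $i$ and $j$.
The formulas
\[
\tilde v_{l-1}^+=e^{-a_l'}\big(v_l^+-r_l^+(v_{l-1})\big),\qquad
\tilde v_l^-=e^{b_l'}v_{l-1}^-+r_l^-(v_{l-1})
\]
define a continuous self-map of the product of the boxes. By Brouwer's Theorem it has
a fixed point, which is a periodic orbit of $g$. As there is none, the triples at good
indices are $e^{-C_2n}$-separated, and so there are at most $e^{Cn}$ of them.
\end{proof}

We say that a partition $P$ has {\em thin boundary} if the $s$-neighbourhood of
$\partial P$ has measure $O(s)$. Monotone functions are differentiable almost
everywhere, so almost every ball with a given centre has this property. Hence, for any
probability measure on a compact manifold, there are finite partitions with thin
boundary and arbitrarily small diameter.

\begin{lem}\label{l.ruelle}
If $P$ has thin boundary, then $H(P^N)/N\le\frac12(\psi_n-D_N)+C/n+Cn/N$.
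\end{lem}

\begin{proof}
Let $\cQ$ be a grid of squares of side about $e^{-C_1n}$, with $C_1$ so large that the
first $n$ iterates of each square have diameter at most $e^{-n}$, and that $g^{\pm1}$
is affine on each square up to an error smaller than the side. Then
$H(P^n\mid\cQ)\le Cne^{-n}\le C$. Let $Q_i$ be the square containing $x_i$. The set
$g(Q_{i-1})$ meets at most $Ce^{a_i^++b_i^+}$ squares, and $g^{-1}(Q_i)$ meets at most
$Ce^{a_i^-+b_i^-}$ squares, where the superscripts denote positive and negative parts.
Encode $(Q_0,\ldots,Q_L)$ either forwards or backwards, whichever is shorter. Since
\[
\textstyle\min\big(\sum(a_i^++b_i^+),\ \sum(a_i^-+b_i^-)\big)
=\frac12\big(\sum\psi(A_i)-D(A)\big),
\]
the entropy of this itinerary is at most $Cn+CL+\frac N2(\psi_n-D_N)$. The
conditional entropy of $P^N$ given the itinerary is at most $CL$.
\end{proof}

Lemma~\ref{l.closing} with $(n,N)=(n_k,n_{k+2})$ shows that
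$\sum_k(\psi_{n_k}-D_{n_k})<\infty$, because the differences
$\psi_{n_k}-\psi_{n_{k+2}}$ telescope. So do the differences $D_{n_k}-D_{n_{k+1}}$. By
Lemma~\ref{l.ruelle} with $(n,N)=(n_k,n_{k+1})$, every partition with thin boundary
is summable. This proves (c)$\Rightarrow$(a).

\section{Construction of the diffeomorphism}\label{Construction}

We fix a summable ergodic system and partitions $P_i$ as in Lemma~\ref{l.markers}. The
diffeomorphism will have the form $\varphi=RG_0\Psi_1\Psi_2\cdots$, where $\Psi_k$ is a
very small perturbation supported in $\cT_k$. The scheme is as follows.
\begin{itemize}
\item A passage through $\cT_k$ composes $q_k$ diffeomorphisms of $B_k$. If this
composition contains $A^{-1}\tau A$, where $A$ is a strong contraction, then a tiny
translation $\tau$ has a large effect. We prepare level $k$ such that the choice of
$\Psi_k$ can produce any passage map $G_k$ from a certain stock.
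\item The floors of $\cT_{k+1}$ cross $B_k$ again and again. So $G_k$ supplies the
factors from which the contractions of level $k+1$ are composed.
\item $\Psi_k$ also selects, for each passage, a word of the given system. The orbit
then follows this word by selecting its subwords at level $k-1$.
\item Selecting a word takes a time proportional to its information content. The
proportions of time lost in this way are summable by (\ref{e.summable}).
\end{itemize}

\subsection{Parameters}

The construction depends on a sparse sequence $k_1<k_2<\ldots$ of {\em special} levels,
which serve to ensure strict ergodicity. Each special level comes with a set of
{\em typical} words and a {\em default} word and lane $(w^*,\lambda^*)$. All of these are
chosen in Section~\ref{Special}. For $k_{i-1}<k\le k_i$, where $k_0=-1$, let
\[
P_{(k)}=P_i,\qquad \ell_k=i+2,\qquad K_k=C_0\,\ell_k!,\qquad
e_k=H(P_{(k)}^{q_k})/q_k+\eps_k ,
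\]
with a large absolute constant $C_0$. We take $q_0$ and the $k_i$ so large that all
constants below which depend only on $\ell_k$ are at most $\log q_k$.

Let $c_k$ be the least power of two which is at least $\sqrt{q_k}$, and $\kappa_k$ the
largest power of two which is at most $q_k^{-2}$. Note that $q_{k+1}^C\le2^{c_k}$. Finally,
let $m_0=q_0$ and
\[
\delta_{k+1}=\begin{cases}m_k/(\ell_kq_k)&k\text{ special},\\ m_k/q_k&\text{otherwise},\end{cases}
\qquad m_{k+1}=\lfloor(1-10\eps_k)\delta_{k+1}q_{k+1}\rfloor .
\]
The number $\delta_k$ will be the rate of contraction available at level $k$. As
$\sum\eps_k=o(1)$, we have $\ell_k/\delta_k\le\ell_k!$.

\subsection{Words and their cost}\label{Words}

Choose sets $M_k$ as in Lemma~\ref{l.markers} with $0<\mu(M_k)\le1/q_{k+2}$, and let
\[
\zeta_k(x)=\omega_k\cdot\min\{t\ge0\mid T^{-t}x\in M_k\}\ \in\T^1 .
\]
For $k\ge1$, let $\Xi_k=q_{k-1}^{-3}\Z/\Z$. For $\xi\in\Xi_k$, let $V(\xi)$ be the set of
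times $0\le t<q_k-q_{k-1}$ such that the $q_{k-1}^{-2}$-neighbourhood of
$\xi+t\omega_{k-1}$ lies in $I_{k-1}^\circ$. These times are $q_{k-1}$-separated, and
(\ref{e.equi}) gives
\begin{equation}\label{e.V}
q_{k-1}\,\#V(\xi)\ \ge\ (1-4\eps_{k-1})q_k .
\end{equation}
At level $0$, we put $\Xi_0=\{0\}$ and $V(0)=\emptyset$.

The {\em $k$-word} $w=w_k(x)$ of a point $x$ consists of
\begin{itemize}
\item the $P_{(k)}$-name of $x$ of length $q_k$;
\item its {\em position} $\xi\in\Xi_k$, obtained by rounding $\zeta_{k-1}(x)$ if $k\ge1$;
\item its {\em subwords} $w[t]=w_{k-1}(T^tx)$ for $t\in V(\xi)$.
\end{itemize}
We only consider words which occur with positive probability. Let $p(w)$ be the measure
of the set of $x$ with $w_k(T^tx)=w$ for some $0\le t<q_k$, and
$n(w)=\lceil\log_2(q_k/p(w))\rceil$. Then $\sum_w2^{-n(w)}\le1$.

We divide $V(\xi)$ into nested {\em groups}. The first $\ell_{k-1}$ and the last
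$\ell_{k-1}$ elements form the first group. We remove them and repeat, until fewer than
$2\ell_{k-1}$ elements are left. In a $k$-word, each group carries a tuple of subwords.
For a tuple $\fa=(w^1,\ldots,w^{2\ell_k})$ of $k$-words, let $n(\fa)$ and $c(\fa)$ be the
least powers of two with
\[
\textstyle n(\fa)\ge c_k+\sum_jn(w^j),\qquad c(\fa)\ge c_k+\sum_jc(w^j).
\]
Here the {\em cost} of a word is $c(w)=n(w)+2\sum n(\fa')$, where $\fa'$ runs through the
tuples carried by its groups. We call $\fa$ a {\em $k$-digit} if
$c(\fa)\le q_k/(\ell_kK_k)$ and, in case $k$ is special, all its entries are typical.

\begin{lem}\label{l.cost}
For $k\ge1$, almost every $x$ and every $q_k$-separated set $S\subseteq\N$,
\[
\limsup_{N\to\infty}\frac1N\sum_{s\in S,\,s<N}c(w_k(T^sx))\ \le\ C(e_k+e_{k-1}).
\]
\end{lem}

\begin{proof}
Let $\mathcal I$ be the information function, in base two, of the partition given by
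$(w_k(T^tx))_{0\le t<q_k}$. These words are determined by the $P_{(k)}$-name of length
$2q_k$ and the rounded values of $\zeta_j(T^tx)$ for $j<k$ and $t<2q_k$. Given the name,
the visits to $M_j$ have at most $(2q_k+1)^6$ possibilities. Given these visits, the
sequence of rounded values has at most $2q_kq_j^3$ possibilities. Hence
\[
\textstyle\int\mathcal I\,d\mu\ \le\ CH(P_{(k)}^{q_k})+Ck\log q_k\ \le\ Cq_ke_k .
\]
For $s-q_k<t\le s$ we have $n(w_k(T^sx))\le\mathcal I(T^tx)+\log_2q_k+1$. Averaging over $t$
and applying the Ergodic Theorem, we obtain the bound $Ce_k$ with $n$ in place of $c$.
The same argument applies at level $k-1$ to the times of the subwords, which are
$q_{k-1}$-separated. Since $c_{k-1}/q_{k-1}\le\eps_{k-1}$, the claim follows.
\end{proof}

\subsection{Jobs and lists}\label{Jobs}

We now describe the stock of passage maps. A {\em lane} of level $k$ is a tuple
$\lambda=(\theta,\pm,\rho,c,\xi)$. Its {\em size} $\rho\in[q_{k+1}^{-3},q_k^{-3}]$ and its
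{\em budget} $c\in[c_k,q_k/(\ell_kK_k)]$ are powers of two, and $\xi\in\Xi_k$ is its position.
Its {\em kind} $\theta$ is the symbol $\sigma$, a power of two in $[1,c]$, or the number $m_k$.
In the last case we require $c=c_k$ and call the lane {\em long}. There are at most
$q_k^{1/5}$ lanes.

A $k$-digit $\fa$ assigns to its $j$-th entry the lane
$(n(\fa),\pm,\kappa_{k+1},c(\fa),\xi)$. Here $\xi$ is the position of that entry, and the sign
is negative exactly for $j\in\{\ell_k,\ell_k+2\}$. If $t$ lies in a group of a word $w$ which
carries a digit, we denote the lane assigned to $w[t]$ by $\lambda_w[t]$.

For each kind and budget, we will define a smooth family $F_{a,b}$, with $a\in[0,1]$ and
$b\in[-1,1]$, of diffeomorphisms of $\R$ supported in $[-10,10]$, such that $F_{0,0}=\Id$ and
\begin{equation}\label{e.family}
\begin{cases}F_{1,0}=\sigma&\text{if }\theta=\sigma,\\
F_{1,b}(y)=4^{-\theta}y+b\quad\text{for }|y|\le1&\text{otherwise}.\end{cases}
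\end{equation}
At level $0$ we take any such families.

A {\em job} of level $k$ consists of a lane, a box $I\times J\subseteq B_k^\circ$ with
$J=y_0+[-10\rho,10\rho]$, and smooth functions $a,b$ supported in $I$ with $\cC^{\ell_k}$-norm
at most $2^{5\ell_kc}$. It defines the map
\[
(x,y_0+\rho y)\ \mapsto\ \big(x,\,y_0+\rho F_{a(x),b(x)}^{\pm1}(y)\big),
\]
which is supported in the box and does not depend on $\xi$. If the lane is not long, the job
may be {\em labelled}. This means that $I$ is cut into intervals of length at least $2^{-3c}$,
each of which carries a $k$-word with position $\xi$ and cost at most $c$.

Let $\eta_k=q_{k+1}^{-10}$. A {\em list} $\cL$ of level $k$ consists of finitely many jobs and
finitely many {\em turned squares} in $B_k^\circ$ of side at most $1/q_{k+1}$. We require that
the intervals $I$ of the jobs are $3\eta_k$-separated, and that the $x$-projection of each
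square is $3\eta_k$-separated from those of the other squares and of all boxes not contained
in it. The {\em map of the list} is the product of the maps of its jobs, except that a map $f$
whose box lies in a turned square is replaced by $Q^{-1}fQ$. Here $Q$ is the quarter turn
$(x,y)\mapsto(-y,x)$ about the centre of the square. Thus, turned jobs move points
horizontally and the other jobs move them vertically. The list {\em avoids} a set
$E'\subseteq\T^1$ if all its boxes and squares have $x$-projections at distance more than
$\eta_k$ from $E'$.

A list determines pairwise disjoint compact sets $S_k(w,\lambda)\subseteq B_k^\circ$, which
consist of the points that are to follow the word $w$ in the lane $\lambda$. For each interval
labelled $w$ in a job with lane $\lambda$, let $I'$ be this interval without the open
$2^{-4c}$-neighbourhoods of its endpoints. It contributes $Q^{-1}(I'\times J)$ to
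$S_k(w,\lambda)$ if the job is turned, and $I'\times I_k^\circ$ otherwise. If $k$ is special, then
$S_k(w^*,\lambda^*)$ contains in addition all {\em idle} points of $B_k^\circ$. These are the points
whose $x$-coordinate has distance at least $\eta_k$ from the projections of all boxes and squares.

\begin{prop}\label{p.step}
Let $k\ge1$. Suppose that the families of level $k-1$, the tower $\cT_k$ and a set
$E_{k-1}'\subseteq\T^1$ of at most $N_{k-1}$ points are given. Then there are families of level $k$
and a list $\cL_{k-1}$ of level $k-1$, which avoids $E'_{k-1}$ and whose map $G_{k-1}$ has compact
support in $\cT_k$, with the following property. For every list $\cL$ of level $k$, there is a
diffeomorphism $\Psi=\Psi_k[\cL]$ supported in $O_{k-1}\cap\cT_k$ such that:
\begin{enumerate}[(a)]
\item $\|\Psi-\Id\|_{\cC^{\ell_k}}\le1/q_k$.
\item The passage map of $G_{k-1}\Psi$ is the map of $\cL$.
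\item For each lane $\lambda$ which is not long, some groups of $V(\xi)$ are declared {\em open},
independently of $\cL$. The other groups contain at most
\begin{equation}\label{e.closed}
(C\ell_{k-1}\eps_{k-1}q_k+4K_kc)/q_{k-1}
\end{equation}
times. Let $V(w,\lambda)$ be the union of the open groups which carry a digit in $w$. For
$t\in V(w,\lambda)$, the set $S_{k-1}(w[t],\lambda_w[t])$ is non-empty and contains
$(RG_{k-1}\Psi)^t(S_k(w,\lambda))$. The latter set has diameter at most $2^{-c_k}$.
\item For every set $E\subseteq\T^2$ of at most $N_k$ points, there is a set $E'\subseteq\T^1$ of at
most $N_k$ points such that we can take $\Psi_k[\cL]=\Psi_k[\emptyset]$ on $E$ whenever $\cL$
avoids $E'$.
\end{enumerate}
\end{prop}

The proof occupies the next three subsections. We omit the index $k$ from
$q,\eps,\ell,K,\delta,\kappa$. Since the coordinates are exchanged at level $k-1$, jobs of that
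level move points horizontally if they are not turned, and vertically if they are.

\subsection{Scripts}\label{Scripts}

We use two types of diffeomorphisms of $B_k$, which we call {\em steps}.
\begin{itemize}
\item An {\em order} is the map of a list of level $k-1$, transported into $B_k$ by a translation.
Its boxes and squares must lie in a set of diameter at most $q_{k-1}^{-2}$. A time $0\le t<q$ is
{\em usable} for it if $R^t$ takes them into $B_{k-1}^\circ$ and $I_k+t\omega_k$ misses $E_{k-1}'$.
\item A {\em kick} is a diffeomorphism which is $1/q$-close to the identity in $\cC^\ell$ and
supported in a prescribed box of diameter at most $2/q$. A time $t$ is usable for it if $R^t$ takes
this box into $O_{k-1}$.
\end{itemize}
To {\em execute} a step $f$ at a usable time $t$ means to make $R^tfR^{-t}$ a part of $G_{k-1}$ if $f$
is an order, and a part of $\Psi$ if $f$ is a kick. The passage map is then the product of all steps
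in the order of execution. All steps will keep distance $q^{-3}$ from $\partial B_k$, and steps
executed at the same time will occupy ranges of heights which are $q^{-3}$-separated. Since the
floors are disjoint, the executed orders therefore form a list $\cL_{k-1}$ which avoids $E'_{k-1}$.

By (\ref{e.equi}), every step has a usable time in every time interval of length $q^{o(1)}$. An order
has at least
\begin{equation}\label{e.usable}
(1-6\eps_{k-1})d/q_{k-1}-q^{o(1)}
\end{equation}
usable times in an interval of length $d$. A {\em script} is a finite sequence of steps. Unless stated
otherwise, each step is executed at its next usable time. Inverses of orders are orders. The bounds
on durations below hold for every starting time and also for the inverse scripts.

Write $\Sigma_\xi=\{(x,y)\in B_k\mid|x-\xi|\le q^{-4}\}$.

\begin{lem}\label{l.contraction}
Let $U'\subseteq U$ be intervals whose endpoints are at least $\eps|U|/10$ apart, with
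$\kappa\le|U|\le1$. Let $p\in U'$ and $j\in\N$. There is a diffeomorphism $A$ supported in $U$ which on
$U'$ is the homothety with centre $p$ and ratio $2^{-j}$, and there are scripts of orders of duration
at most $(1+7\eps_{k-1})j/(2\delta)+q^{o(1)}$ with the following products.
\begin{enumerate}[(a)]
\item Given intervals $W'\subseteq W\subseteq I_k$ whose endpoints are $q^{-3}$-separated: a map
supported in $U\times W$ which equals $A\times\Id$ on $U\times W'$.
\item Given $\xi$, if $U\subseteq I_k$: a map supported at heights in $U$ which equals $\Id\times A$ on
$\Sigma_\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a power of two $\rho=q^{-o(1)}|U|$ with $\rho\le\min(q_{k-1}^{-3},\eps|U|/1000)$. We use jobs of
level $k-1$ with size $\rho$, budget $c_{k-1}$ and $b=0$. In case (a) they are not turned, and $a=1$ on
$W'$. In case (b) each fills a turned square centred on the line $x=\xi$, and $a=1$ on the middle half
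of its side. The norms of these functions are at most $q^{4\ell_{k-1}}$, so they are admissible.

By Lemma~\ref{l.sigma}(a), $q^{o(1)}$ jobs of kind $\sigma$ halve $U'$ about $p$. We repeat this until the
image lies in $[p-\rho,p+\rho]$, or until the ratio $2^{-j}$ is reached. Then we apply long jobs centred at
$p$, each of which contracts by $4^{-m_{k-1}}$, and finish with fewer than $2m_{k-1}=q^{o(1)}$ halvings.
If $k-1$ is special, we execute the long jobs only at every $\ell_{k-1}$-th usable time. The bound on the
duration follows from (\ref{e.usable}) and the definition of $\delta$.
\end{proof}

Contractions turn kicks into large shears. Let $c\ge c_k$ and $j=10\ell c$. Take $A$ as in part (b), and let
$\tau^s$ be the flow of a standard bump vector field which is supported in $U$ and equals $1$ on $U'$. Then
\begin{equation}\label{e.shear}
D_s=A^{-1}\tau^{2^{-j}s}A\qquad\text{satisfies}\qquad D_s(y)=y+s\quad\text{if }y,y+s\in U'.
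\end{equation}
If $u$ is supported in $\{|x-\xi|\le q^{-4}\}$ and $\|u\|_{\cC^\ell}\le2^{6\ell c}$, then
$(x,y)\mapsto(x,\tau^{2^{-j}u(x)}y)$ is a kick, since its $\cC^\ell$-distance to the identity is at most
$q^{C\ell}2^{-4\ell c}$. So $(x,y)\mapsto(x,D_{u(x)}y)$ is the product of a script of duration at most
$12\ell c/\delta$. Only the kick depends on $u$.

Let $B'=[\eps/2,1-\eps/2]\times I_k^\circ$. Conjugating with a horizontal contraction of $B'$ into
$\Sigma_{1/2}$, we obtain a script which equals $(x,y+u(x))$ at all points of $B'$ whose image lies in $B'$.
Here $u$ is any function supported in $[\eps/2,1-\eps/2]$ with $\|u\|_{\cC^\ell}\le2^{5\ell c}$. In the same
sense we obtain the horizontal shears $(x+u(y),y)$ with $u$ supported in $I_k^\circ$. For these, use part (a)
and a bump field supported in the $q^{-4}$-neighbourhood of $p$ which equals $1$ on $A(U')$.

\subsection{The script of level $k$}\label{MainScript}

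The script begins with a part $\Gamma$ which moves each job of $\cL$ into a strip reserved for its lane. Then
all lanes work simultaneously, and finally $\Gamma^{-1}$ is executed. The orders, the boxes of the kicks and
all execution times will be independent of $\cL$. Hence so is $\cL_{k-1}$.

We measure heights from the centre of $I_k$. The part $\Gamma$ consists of three stages, in which all shears
use $c=c_k$.
\begin{enumerate}[($\Gamma$1)]
\item Apply $(x,y)\mapsto(x,\kappa y)$ on $B'$. This is a vertical contraction conjugated by a horizontal one.
From now on we use the height $Y=y/\kappa$, so that points of $B_k^\circ$ keep their coordinates. Number the
lanes by $r=0,1,\ldots$, starting with $\lambda^*$ if $k$ is special, and reserve the strip $|Y-100r|\le40$ for
lane $r$. All these strips have heights in $I_k^\circ$.
\item Turn the squares. First lift them by a vertical shear to different heights in $2\le Y\le10$. Then apply the
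shears $(x,Y+x)$, $(x-Y,Y)$, $(x,Y+x)$ about their centres, whose product is the quarter turn, and lower them
again. All shears are cut off within distance $\eta_k$ of the relevant projections. A square of side $s$ stays
over its own $x$-projection and needs a range of heights of length $2s+2\eta_k$. These lengths add up to at most
$3$, so the ranges can be taken disjoint, and even disjoint from any $N_k$ given heights.
\item For each job, translate $I\times[-1,1]$ vertically such that the centre of $J$ moves to the centre of the
strip of its lane. This is a single shear, cut off within distance $\eta_k$ of the intervals $I$.
\end{enumerate}
Idle points keep their coordinates throughout, and so they end up in lane $0$.

In the strip of a lane $\lambda=(\theta,\pm,\rho,c,\xi)$ with number $r$, we use the coordinates
$\hat x=(x-\xi)/\kappa$ and $\hat y=Y-100r$. Let $D_s$ be as in (\ref{e.shear}), with $U'=[-9,9]$ and $U=[-10,10]$
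in the coordinate $\hat y$. We first define the families of level $k$. For $\theta=\sigma$, we use the double
commutator familiar from simplicity proofs for groups of homeomorphisms:
\[
F_{a,b}=[\sigma_1D_{5a}^{-1}\sigma_1^{-1}D_{5a},\ \sigma_2].
\]
The map $D_5^{-1}\sigma_1^{-1}D_5$ is supported in $[-6,-4]$ and thus commutes with $\sigma_1$ and $\sigma_2$. So
$F_{1,0}=\sigma$ by Lemma~\ref{l.sigma}(b). For the other kinds, let $A_1$ be the contraction of $[-1,1]$ about $0$
by $2^{-\theta}$ with support in $[-2,2]$, given by Lemma~\ref{l.contraction}. Let $A_2$ be its translate with
centre $5$, and
\[
F_{a,b}=D_{b-5a}\,(A_1^{-1}A_2)\,D_{5a}\,(A_1A_2^{-1}).
\]
For $a=1$ and $|y|\le1$, this acts as
$y\mapsto2^{-\theta}y\mapsto5+2^{-\theta}y\mapsto5+4^{-\theta}y\mapsto b+4^{-\theta}y$. In both cases $F_{0,0}=\Id$, so
(\ref{e.family}) holds. We use the same maps $A$ in all lanes with the same kind and budget.

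Both formulas are scripts acting on $\Sigma_\xi$, in which $a$ and $b$ may depend on $x$. The factors
$\sigma_1,\sigma_2$ are composed of turned jobs of kind $\sigma$ and size $\kappa$. The two factors in each bracket
$(A_1^{\pm1}A_2^{\mp1})$ are executed simultaneously. Every step preserves $\Sigma_\xi$, the kicks are supported
there, and the orders cancel if the kicks are removed. So the product is the identity outside $\Sigma_\xi$.

The lane runs through the following stages.
\begin{enumerate}[(L1)]
\item Contract $[\eps/2,1-\eps/2]\times\{|\hat y|\le30\}$ horizontally and affinely into $\Sigma_\xi$. For this,
contract by a factor of about $q^{-5}$ about $1/2$, and then by the same factor about $\xi$ along an arc which
contains both points.
\item Apply $\hat y\mapsto\rho F_{a,b}^{\pm1}(\hat y/\rho)$. Here $a,b$ are the sums of the functions of the jobs with
lane $\lambda$, transported by (L1). This is the above script conjugated by a contraction of $[-10,10]$ by $\rho$
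with support in $[-20,20]$.
\item Contract $\{|\hat y|\le1\}$ vertically by $4^{-c}$ on $\Sigma_\xi$. Apply a shear $\hat y\mapsto D_{u(x)}\hat y$,
with $u$ as specified in Section~\ref{Tape}. Then contract $\{|\hat x|,|\hat y|\le1\}$ horizontally about
$\hat x=0$ by $2^{-c}$.
\item During the times $[Kc,q-Kc]$, run the tape of Section~\ref{Tape}. Its product is the identity.
\item Undo (L3), and then (L1).
\end{enumerate}
Long lanes omit (L3), its inverse and (L4).

Transport by (L1) multiplies $\cC^\ell$-norms by at most $q^{11\ell}$, so all shears are admissible. As
$\ell/\delta\le\ell!$, we can fix $C_0$ such that $\Gamma$ takes time at most $Kc_k/10$, and such that each of (L1),
(L2), (L3) and (L5) takes time at most $Kc/10$ in a lane which is not long. In a long lane, the two brackets take
an additional time of at most
\[
(1+7\eps_{k-1})m_k/\delta+q^{o(1)}\ \le\ (1-2\eps_{k-1})q .
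\]
So the whole script fits into $q$ units of time.

The product of a lane is (L2) conjugated by (L1). It acts as the map of each job on the image of its box, and as
the identity elsewhere. On each box, $\Gamma$ is a translation in the coordinates $(x,Y)$, preceded by the quarter
turn if the job is turned. Conjugation by $\Gamma$ therefore gives the map of $\cL$. This proves
Proposition~\ref{p.step}(b). Part (a) holds since the executed kicks have disjoint boxes.

\subsection{The tape}\label{Tape}

Let $\ell'=\ell_{k-1}$. We call $\{|\hat x|,|\hat y|\le10\}$ the {\em station} of the lane. A group of $V(\xi)$ is
{\em open} if all its times lie in $[Kc,q-Kc]$ and are usable for an order which fills the station. By
(\ref{e.equi}), at most $3\eps_{k-1}q/q_{k-1}$ times of $V(\xi)$ are not usable. The groups which are not contained in
$[Kc,q-Kc]$ have at most $4Kc/q_{k-1}+C\ell'$ elements. This gives (\ref{e.closed}).

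The letters of the tape are the $(k-1)$-digits and a {\em blank}. Two digits belong to the same class if they assign
the same sequence of lanes. The blank forms a class of its own. It has $n=c_{k-1}$ and assigns lanes of this kind,
with size and signs as for digits. If $k-1$ is special, all its entries are the default word of that level, and its
lanes have the budget and position of the default lane. Otherwise it has no entries, and its lanes have budget
$c_{k-1}$ and position $0$.

There are $q^{o(1)}$ classes. Choose for them intervals in $[-1,1]$ with lengths and gaps $q^{-o(1)}$. Since
$\sum_w2^{-n(w)}\le1$, a class with $n(\fa)=n$ has at most $2^n$ letters, and $2^n\ge q$. So we can choose maps
\[
f_\fa(y)=4^{-n(\fa)}y+b_\fa
\]
such that the intervals $Z_\fa=f_\fa([-1,1])$ lie in the interval of their class, at distance at least $4^{-n(\fa)}$ from
each other and from its endpoints.

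Let $\Pi$ be the order which consists of one unturned job in the station for each class, with the kind and budget of
that class, size $\kappa$, and $a=1$, $b=b_\fa$ on $Z_\fa$. If $c'$ is the budget of the class, these functions need to
vary only on the scale $4^{-n}\kappa\ge2^{-3c'}$, so they are admissible. Let $\Pi'$ be the same order with the
coordinates exchanged, for which the station is a turned square. Then
\[
\Pi(\hat x,\hat y)=(f_\fa\hat x,\hat y)\ \text{ on }[-1,1]\times Z_\fa,\qquad
\Pi'(\hat x,\hat y)=(\hat x,f_\fa\hat y)\ \text{ on }Z_\fa\times[-1,1].
\]
At the $2\ell'$ times of each open group we execute, from left to right,
\begin{equation}\label{e.tape}
\underbrace{\Id,\ldots,\Id,\ \Pi,\ \Pi'^{-1}}_{\text{first }\ell'\text{ times}},\qquad
\underbrace{\Pi',\ \Pi^{-1},\ \Id,\ldots,\Id}_{\text{last }\ell'\text{ times}} .
\end{equation}
Here $\Id$ stands for the jobs of $\Pi$ with $a=b=0$. As the groups are nested, the total product is the identity.

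At the $j$-th time of a group, each job receives the $j$-th lane of its class. It is labelled such that $Z_\fa$ carries
the $j$-th entry of $\fa$. The job of a blank without entries stays unlabelled. We place the cut points in the middle
thirds of the gaps between the $Z_\fa$, and the endpoints of the jobs' intervals in the gaps between the classes. Call
the $2^{-4c'}$-neighbourhoods of the cut points and the $\eta_{k-1}$-neighbourhoods of the endpoints {\em exceptional
intervals}. The gaps are more than $100q$ times longer than these intervals. We can therefore vary the points with the
time such that
\begin{equation}\label{e.stagger}
\text{within a lane, the exceptional intervals of different times are disjoint.}
\end{equation}

Let $w$ be a $k$-word with position $\xi$ and $c(w)\le c$. Let $\fa_1,\ldots,\fa_m$ be the tuples on its open groups, from
the outermost inwards, where tuples which are not digits are replaced by the blank. The interval
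\[
Z(w)=f_{\fa_1}\cdots f_{\fa_m}([-1,1])
\]
has radius at least $2^{-c(w)}\ge2^{-c}$. In (L3), we let $u$ be equal to the centre of $Z(w)$ on each interval $I'$ with
label $w$, and cut it off inside the labelled interval. If $k$ is special, then in lane $0$ we also let $u$ be the centre
of $Z(w^*)$ on the projection of the idle points, and cut it off within distance $\eta_k/2$. This function has norm at
most $2^{5\ell c}$, and it is transported by (L1).

Now let $z\in S_k(w,\lambda)$. After (L1), the point lies in $\Sigma_\xi\cap\{|\hat y|\le1\}$. Stage (L2) preserves this set
and the $x$-coordinate. So (L3) takes the point into $[-1,1]\times Z(w)$. During the first half of the outermost open
group, it moves as
\[
(\hat x,f_{\fa_1}y')\ \mapsto\ (f_{\fa_1}\hat x,f_{\fa_1}y')\ \mapsto\ (f_{\fa_1}\hat x,y'),
\]
where $y'\in f_{\fa_2}\cdots f_{\fa_m}([-1,1])$. The inner groups bring it back to the last of these positions, and the
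second half retraces the path. At each time of the group, the coordinate on which the labels depend lies in $Z_{\fa_1}$.
By induction, the analogous statement holds for all open groups. This is the inclusion in Proposition~\ref{p.step}(c),
and the sets $S_{k-1}(w[t],\lambda_w[t])$ are non-empty by construction. After (L3), the image of $S_k(w,\lambda)$ has width
at most $2\kappa2^{-c}$ and height at most $2\kappa4^{-c}$. The tape never makes it wider than that, and stretches its height
by at most $2^c$. This proves (c).

For (d), note that each point of $E$ lies in the box of at most one executed kick. If this kick belongs to a vertical
shear, it depends on $\cL$ at that point only through the value of a function at one value of the original coordinate
$x$. We put this value into $E'$. If $\cL$ avoids it, the function has the same value there as for the empty list. If the
kick belongs to the horizontal shear in ($\Gamma$2) or to its inverse, the point determines one height, and we choose the
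ranges in ($\Gamma$2) to miss it. This completes the proof of Proposition~\ref{p.step}.\qed

\subsection{The limit}\label{Limit}

We apply Proposition~\ref{p.step} for $k=1,2,\ldots$ and put $\Psi_k=\Psi_k[\cL_k]$. It remains to specify $z_{k+1}$ and
$E_k'$. If $k$ is not special, we let $z_{k+1}=z_k$ and $E_k'=\emptyset$.

Fix a dense sequence $(p_i)$ in $\T^2$. The map
\[
\varphi_k=RG_0\Psi_1\cdots\Psi_{k-1}\Psi_k[\emptyset]
\]
is known after the $k$-th application. By repeated use of Lemma~\ref{l.passage}, as in (\ref{e.conjugacy}) below, it is
conjugate to $R$ by a diffeomorphism which is the identity on $O_k$. Suppose $k=k_i$. By (\ref{e.equi}), the backward
$\varphi_k$-orbit of $p_i$ enters $O_k$ after fewer than $N_k$ steps. Let $z_{k+1}$ be its first point in $O_k$ and $E$ the
orbit segment from $z_{k+1}$ to $p_i$. We take $E_k'$ from part (d), and choose $\Psi_k=\Psi_k[\emptyset]$ on $E$.

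The $\Psi_k$ have disjoint supports, and $\ell_k\to\infty$. By part (a),
\[
\varphi=g_0,\qquad\text{where}\qquad g_k=RG_k\Psi_{k+1}\Psi_{k+2}\cdots,
\]
is a $\cC^\infty$-diffeomorphism. Let $h_k$ be the conjugacy of Lemma~\ref{l.passage} for $\chi=G_{k-1}\Psi_k$. It commutes
with all $\Psi_j$ with $j>k$, as these are supported outside $\cT_k$. Hence $g_{k-1}=h_kg_kh_k^{-1}$ and
\begin{equation}\label{e.conjugacy}
\varphi=\Phi_kg_k\Phi_k^{-1},\qquad\Phi_k=h_1\cdots h_k .
\end{equation}
If $\Lambda_k\ge1$ is the Lipschitz constant of $G_k^{\pm1}$, then $\Lambda_k\le(2\Lambda_{k-1})^{q_k}$, and $h_k$ has Lipschitz
constant at most $(2\Lambda_{k-1})^{2q_k}$. By induction, $G_k$ and $\Phi_k$ have Lipschitz constants at most $\exp(C'q_k^2)$,
where $C'$ depends on $G_0$.

\section{Isomorphism and strict ergodicity: Proof of Theorem~\ref{t.main}}\label{Isomorphism}

\subsection{The proportion of lost time}

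A {\em $k$-block} is an orbit segment $y,Ty,\ldots,T^{q_k-1}y$ such that $\zeta_k(y)\in I_k^\circ$ and $T^ty\notin M_k$ for
$0<t\le q_k$. Its word is $w_k(y)$. Different $k$-blocks are disjoint, and by (\ref{e.equi}) they cover measure at least
$1-4\eps_k$.

We call a $k$-block {\em assigned} if it starts at a time $t$ of a $(k+1)$-block with word $w$, and $t$ lies in a group of $w$
which carries a digit. Its word is then $w[t]$, and we give it the lane $\lambda_w[t]$. Let $X_k$ be the set of points which lie
in an assigned $(k+1)$-block, say with word $w$ and lane $\lambda$, and in a $k$-block which starts at a time in $V(w,\lambda)$.
If $k$ is special, let $\gamma_k$ be the measure of the union of the $k$-blocks whose word is not typical. Otherwise let
$\gamma_k=0$.

\begin{lem}\label{l.loss}
For $k\ge1$ we have $\mu(X\setminus X_k)\le b_k+b_{k+1}$, where
\[
b_k=C\ell_k^2K_k(e_k+e_{k-1})+2\ell_k\gamma_k .
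\]
\end{lem}

\begin{proof}
By the Ergodic Theorem, we may estimate densities of times along a typical orbit. The $(k+1)$-blocks which do not meet $M_k$
cover density at least $1-\eps_k$. In such a block, every time in $V(\xi)$ starts a $k$-block. By (\ref{e.V}), the $k$-blocks
belonging to groups cover density at least $1-C\eps_k$.

By Lemma~\ref{l.cost}, the sum of $c(\fa)$ over all groups of $(k+1)$-blocks is at most $C(e_k+e_{k-1})$ per unit of time. A group
with $c(\fa)>q_k/(\ell_kK_k)$ covers $2\ell_kq_k\le2\ell_k^2K_kc(\fa)$ times. Groups containing a word which is not typical cover
density at most $2\ell_k\gamma_k$. So the assigned $k$-blocks cover density at least $1-b_k$, and the same holds at level $k+1$.

It remains to discard the groups which are not open. By (\ref{e.closed}), in an assigned $(k+1)$-block with budget $c$ they cover
at most $C\ell_k\eps_kq_{k+1}+4K_{k+1}c$ times. Each $(k+1)$-digit gives its budget to $2\ell_{k+1}$ blocks, so these budgets add up to
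at most $C\ell_{k+1}(e_{k+1}+e_k)$ per unit of time. Increasing $C$, we obtain the claim.
\end{proof}

If $x$ is the $t$-th point of an assigned $k$-block with word $w$ and lane $\lambda$, counting from $t=0$, let
\[
C_k(x)=\varphi^t\Phi_k(S_k(w,\lambda))=\Phi_kg_k^t(S_k(w,\lambda)).
\]
Since $g_k^t(B_k)=R^tB_k$, the compact sets belonging to different triples $(w,\lambda,t)$ are disjoint.

\begin{lem}\label{l.nested}
For $x\in X_k$, the set $C_k(x)$ is non-empty and contains $C_{k+1}(x)$. Moreover, $\diam C_{k+1}(x)\le d_k$, where $d_k\to0$ does not
depend on $x$.
\end{lem}

\begin{proof}
Let $w,\lambda$ belong to the $(k+1)$-block of $x$, and let $x$ be the $t$-th point of the $k$-block starting at time
$s\in V(w,\lambda)$. As $h_{k+1}$ is the identity on $B_{k+1}$, we have
\[
C_{k+1}(x)=\Phi_kg_k^t\big(g_k^s(S_{k+1}(w,\lambda))\big).
\]
On $\cT_{k+1}$ we have $g_k=RG_k\Psi_{k+1}$, so Proposition~\ref{p.step}(c) gives the first assertion. On $B_k$ we have $g_k^t=R^tG_k$ for
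$0<t<q_k$. So we can take $d_k=\exp(2C'q_k^2)\,2^{-c_{k+1}}$.
\end{proof}

We fix a point in each non-empty set $C_k(x)$. This defines a measurable map $\Theta_k:X_k\to\T^2$ with finitely many values, which we
extend by a constant to $X$.

\subsection{Choice of the special levels}\label{Special}

Suppose that $k_{i-1}$ has been chosen, and continue the construction with levels which are not special. As $P_i$ is summable and
$q_k\ge n_k$, the corresponding bounds $b_k$ form a convergent series. With $\ell=i+2$, choose $j=j_i\ge k_{i-1}+3$ such that
\[
2\sum_{m\ge j-1}b_m\ \le\ 2^{-i-3}/(i\ell).
\]
For $k\ge j+2$, let $\Omega=\bigcap_{m=j-1}^{k-2}X_m$. The set $\Omega$, the map $\Theta_j$ and the $k$-blocks are determined before
Proposition~\ref{p.step} is applied at level $k$. They do not depend on whether $k$ is special.

Call a $k$-block {\em typical} if at most $q_k/i$ of its points lie outside $\Omega$, and the empirical distribution of $\Theta_j$ along it
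has Wasserstein distance at most $1/i$ from $(\Theta_j)_*\mu$. A word is {\em typical} if it is the word of a typical block. By Markov's
inequality, the blocks violating the first condition cover measure at most $2^{-i-3}/\ell$. By the Ergodic Theorem, the measure covered by
those violating the second tends to zero as $k\to\infty$. We now fix $k=k_i$ so large that the following hold.
\begin{enumerate}[(i)]
\item $\gamma_k\le2^{-i-2}/\ell$.
\item There is a typical word $w^*$ such that $(w^*,\ldots,w^*)$ is a digit. This follows from (i) and Lemma~\ref{l.cost} once
$e_k+e_{k-1}$ is small. We let $\lambda^*$ be the first lane of this digit.
\item $(i+3)^2(i+3)!\sum_{m\ge k}\big(H(P_{i+1}^{q_m})/q_m+\eps_m\big)\le2^{-i}$.
\end{enumerate}
This completes the definition of $\varphi$. By (i) and (iii), $\sum_kb_k<\infty$.

\subsection{The isomorphism}

By the Borel-Cantelli Lemma, almost every $x$ lies in $X_k$ for all large $k$. By Lemma~\ref{l.nested}, the sets $C_k(x)$ then decrease to a
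single point $\Theta(x)=\lim_k\Theta_k(x)$. Since $\sum1/q_k<\infty$, almost every $x$ is the last point of its $k$-block for only finitely many
$k$. For the other large $k$ we have $C_k(Tx)=\varphi(C_k(x))$. Hence $\Theta\circ T=\varphi\circ\Theta$ almost everywhere.

If $\Theta(x)=\Theta(x')$, then $x$ and $x'$ have the same triple $(w,\lambda,t)$ for all large $k$. This triple determines the atom of $P_{(k)}$
which contains the point. So $\Theta$ is injective on a set of full measure. Thus it is an isomorphism between $(X,\mu,T)$ and
$(\T^2,\nu,\varphi)$, where $\nu=\Theta_*\mu$.

\subsection{Strict ergodicity}

So far we have only followed orbits which imitate $T$. The next lemma concerns all orbits.

\begin{lem}\label{l.allorbits}
Every forward orbit of $g_k$ visits $O_k$. If $k$ is special, it visits $\bigcup_{w,\lambda}S_k(w,\lambda)$ with lower density at least
$(1-C/\ell_k)/q_k$.
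\end{lem}

\begin{proof}
Let $q=q_{k+1}$. We use the words `horizontal' and `height' as in the description of the script of level $k+1$. An orbit which enters
$\cT_{k+1}$ runs through its floors in order. The steps of the script move points by at most $2/q$, except for the horizontal contractions in
$\Gamma$, (L1) and their inverses. These occupy at most $q^{2/3}$ floors in total. The $\Psi_j$ with $j>k+1$ also move points by at most $2/q$.
Cut the orbit into segments of length $N_k$. All but a proportion $N_kq^{-1/3}\le\eps_k$ of them stay within distance $q^{-1/2}$ of an orbit
segment of $R$. By (\ref{e.equi}), the orbit visits $O_k$, and it visits $B_k^\circ$ with lower density at least $(1-7\eps_k)/q_k$.

Let $k$ be special. Call a visit to $B_k^\circ$ a {\em miss} if it lies in none of the sets $S_k(w,\lambda)$. Visits outside $\cT_{k+1}$ are idle, so
they are not misses. During a passage through $\cT_{k+1}$, a miss can occur at time $t$ in two ways only. Either the height of the point is within
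$\eta_k$ of a turned square or an unlabelled job executed at time $t$, or it lies in an exceptional interval of that time.

The scripts $\Gamma^{\pm1}$ account for at most $q^{2/3}$ times. Between them, the point stays in the strip of one lane, or outside all strips. In one
lane there are $q^{o(1)}$ kicks and orders of kind $\sigma$. There are at most $Cq/(\ell_kq_k)$ long jobs, as $k$ is special, and at most
$q/(\ell_kq_k)$ orders $\Pi'^{\pm1}$ by (\ref{e.tape}). All other steps consist of labelled jobs which are not turned. They do not change the height,
so by (\ref{e.stagger}) each uninterrupted run of them produces at most one miss. Altogether, there are at most $Cq/(\ell_kq_k)$ misses per passage.
\end{proof}

{\em Unique ergodicity.} Let $k=k_i$ and $j=j_i$. All labels in $\cL_k$ are typical words, and so is $w^*$. By Lemma~\ref{l.allorbits} and
(\ref{e.conjugacy}), every $\varphi$-orbit consists, up to a set of times of upper density $C/i$, of disjoint segments
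\begin{equation}\label{e.segment}
\big(\varphi^t\Phi_k(z)\big)_{0\le t<q_k},\qquad z\in S_k(w,\lambda),\quad w\text{ typical}.
\end{equation}
Let $y$ be the first point of a typical block with word $w$. If $T^ty\in\Omega$, then $T^ty$ lies in an assigned $(k-1)$-block. Suppose that the group of
this block is open for $\lambda$. Then Proposition~\ref{p.step}(c) and Lemma~\ref{l.nested} give
\[
\varphi^t\Phi_k(z)\ \in\ C_{k-1}(T^ty)\ \subseteq\ C_j(T^ty),
\]
so that $\varphi^t\Phi_k(z)$ is within distance $d_{j-1}$ of $\Theta_j(T^ty)$. By typicality, (\ref{e.closed}) and $K_kc\le q_k/\ell_k$, this applies to all but
$Cq_k/i$ times $t$. Hence the empirical distribution of (\ref{e.segment}) is within $C/i+d_{j-1}$ of $(\Theta_j)_*\mu$. The same is then true, with a larger
$C$, for every limit of empirical distributions of any forward orbit. As $i\to\infty$, we have $(\Theta_{j_i})_*\mu\to\nu$. So every orbit is equidistributed
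with respect to $\nu$, and $\varphi$ is uniquely ergodic.\smallskip

{\em Minimality.} Let $k=k_i$, and recall from Section~\ref{Limit} the segment $E$, which leads from $z_{k+1}$ to $p_i$ in $n<N_k$ steps. On $E$ we have
$\Psi_k=\Psi_k[\emptyset]$. Further, $\Psi_{k+1}$ is the identity on $E$, because $z_{k+1}\notin\cT_{k+1}$ and the other points of $E$ lie outside $O_k$. So $E$ is an
orbit segment of $RG_0\Psi_1\cdots\Psi_{k+1}$, and this map is $C/q_{k+2}$-close to $\varphi$. As $z_{k+2}=z_{k+1}$, the set $\varphi^n(O_{k+2})$ lies within distance
$C^{N_k}/q_{k+2}$ of $p_i$, where $C$ depends only on $\varphi$. This distance tends to zero as $i\to\infty$. Since $\Phi_{k+2}$ is the identity on $O_{k+2}$, every
$\varphi$-orbit visits $O_{k+2}$ by Lemma~\ref{l.allorbits}. Hence every orbit is dense.

This proves (a)$\Rightarrow$(b) and completes the proof of Theorem~\ref{t.main}.\qed

\section{Summable and non-summable systems}\label{Examples}

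\subsection{Proof of Corollary~\ref{c.examples}}

We have to check summability. In (a), the preimages of half-open arcs under eigenfunctions generate the $\sigma$-algebra, and each of them defines a partition with
at most $2n$ names of length $n$. In (b), the $k$-th term of (\ref{e.summable}) is $O(k^{-1-\eps})$, and the listed examples have linear complexity. In (c), take $P$
with thin boundary and a partition $\cQ$ into $\exp(O(n^\gamma))$ sets whose first $n$ iterates have diameter at most $1/n$, where we may assume $\gamma>0$. Then
$H(P^n)\le H(\cQ)+C=O(n^\gamma)$. In (d), the summable partitions of the individual systems together generate the joining.\qed

\subsection{Proof of Theorem~\ref{t.generic}}

Let $P$ be the partition of $\T^1\times\Z/2\Z$ given by the second coordinate. Call $n$ {\em rich} for $u$ if the following holds for every set of at most
$\exp(n/\sqrt{\log^*n})$ binary words of length $n$: the points whose $P$-name differs from one of these words in at most $n/10$ places have measure less than $1/2$.
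For fixed $n$, this is an open condition on $u$.

Given $u$ and $L\in\N$, take $n$ large and a Rokhlin tower for the rotation of height $100n$ and measure at least $0.99$. On every $L$-th floor, add a fair bit to $u$.
We choose these bits as functions on the base which are independent of each other and of the values of $u$ along the tower. This changes $u$ on a set of measure at
most $1/L$. Consider a point in one of the lowest $99n$ floors, and condition on its floor and its old name. Its new name contains at least $n/L-2$ consecutive pieces
of length $L$, on which the old name is flipped independently with probability $1/2$. Each piece differs from a given word in at least $L/2$ places with probability
at least $1/2$. By Hoeffding's inequality, the probability of at most $n/10$ differences in total is at most $\exp(-n/(CL))$. So $n$ is rich for the new function if it
is large enough. It follows that for a residual set of $u$ there are infinitely many rich $n$.

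Suppose that the skew product is summable. Then there is a summable partition $P'$ into two sets which differs from $P$ on a set of measure less than $1/1000$. Outside a
set of measure $1/100$, the two names of length $n$ differ in at most $n/10$ places. By (\ref{e.summable}) and monotonicity, $H(P'^n)\le Cn/\log^*n$. By Markov's inequality,
$\exp(10Cn/\log^*n)$ names of $P'$ cover measure at least $9/10$. Hence no large $n$ is rich.

So the generic skew product is not summable. It is then also ergodic. Otherwise $u$ would be a coboundary, and the system would consist of two copies of the rotation,
which is summable.\qed

\end{document}
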